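\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Wolff's circular Kakeya theorem for Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Def}{\operatorname{def}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
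\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
Let $\calC$ be a $t$-dimensional family of circles, and assume that $E \subset \R^{2}$ contains an Ahlfors $s$-regular subset of every circle in $\calC$. I prove the sharp bound
\[ \Hd E \geq s + \min\{t,1\}. \]
The same holds for every family of $C^{k}$ curves which quantitatively forbids tangencies of order $k$, and under a much weaker hypothesis than Ahlfors regularity.
\end{abstract}

\maketitle

\section{Introduction}

How small can a planar set be, if it contains a piece of every curve from a large family? Below, I recall what is known for circles and lines, concentrating on the case where the pieces are fractal.

In 1968, Besicovitch and Rado \cite{BR} and Kinney \cite{Ki} constructed sets of zero area containing a circle of every radius. Wolff \cite{Wo1} proved in 1997 that such sets have Hausdorff dimension $2$. More generally, identify a circle with its centre and radius, and let $\calC \subset \R^{3}$ be a family of circles with $\Hd \calC = t$. Then the union of the circles has dimension $1 + \min\{t,1\}$, see \cite{Wo3,KOV}. If $E$ only contains an $s$-dimensional subset of every circle in $\calC$, the corresponding bound would be
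\begin{equation}\label{goal} \Hd E \geq s + \min\{t,1\}. \end{equation}
Such sets $E$ are called circular $(s,t)$-Furstenberg sets. For $t \leq s$, the bound \eqref{goal} is true, by work of F\"assler, Liu and Orponen \cite{FLO} and Pramanik, Yang and Zahl \cite{PYZ}. Zahl \cite{Za} extended this to smooth curves with tangencies of higher order. For $s < t < 2 - s$, the bound \eqref{goal} is false. Indeed, Wolff's lattice examples \cite{Wo2} for lines have dimension $(3s + t)/2$, and an inversion turns them into examples for circles. For lines, these examples are the worst possible by the theorem of Ren and Wang \cite{RW}. For circles, lower bounds in the range $t > s$ can be found in \cite{Li,GHORT}.

The pieces in the lattice examples are very irregular: over long ranges of scales, they look like isolated points. Recently, Orponen and Shmerkin \cite{OS} and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} showed that, for lines, this is the reason for the failure of \eqref{goal}. If the pieces are ``spread out'', for instance Ahlfors regular, then \eqref{goal} holds for all $t$. This raises the following question.

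\begin{question}\label{Q} Does \eqref{goal} hold for circles, and for more general curves, if the pieces are Ahlfors regular? For example, if $E$ contains a bi-Lipschitz copy of the middle-thirds Cantor set on a circle of every radius, is $\Hd E \geq 1 + \log 2/\log 3 \approx 1.63$? \end{question}

In the example, the bound from \cite{FLO,PYZ} is $2s \approx 1.26$, and no theorem about arbitrary $s$-dimensional pieces can give more than $(3s + 1)/2 \approx 1.45$. The results of \cite{CSWZ} also cover planes in $\R^{3}$, and circles can be lifted to that setting. However, the relevant planes then have their normals on a conic. A conic is nearly straight at all small scales, which is exactly what the hypothesis of \cite{CSWZ} forbids. As far as I know, Question \ref{Q} has been open.

The purpose of this paper is to answer it in the affirmative. The statement needs two definitions. Write $\|h\| := \max_{0 \leq i \leq k} \sup |h^{(i)}|$ for $h \in C^{k}([0,1])$.

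\begin{definition} Let $k \geq 1$ and $A \geq 1$. A non-empty family $\calF \subset C^{k}([0,1])$ is \emph{$(k,A)$-cinematic}, if $\|f\| \leq A$ for all $f \in \calF$, and
\begin{equation}\label{cinematic} \|f - g\| \leq A \max_{0 \leq i \leq k} |f^{(i)}(x) - g^{(i)}(x)|, \qquad f,g \in \calF, \: x \in [0,1]. \end{equation}
The dimension of $\calF$ is computed with respect to $\|\cdot\|$. \end{definition}

This is the non-tangency condition of \cite{PYZ,Za}, without any additional smoothness. Bounded families of polynomials of degree at most $k$ are examples.

\begin{definition} Let $\nu$ be a Borel probability measure on $\R$. An integer $c \geq 0$ is a \emph{$D$-gap} of $\nu$ at $x$, if
\[ \nu(B(x,2^{-c - D})) > \tfrac{1}{2}\nu(B(x,2^{-c})). \]
The measure $\nu$ is \emph{diffuse}, if for $\nu$ almost every $x$, the upper density of the set of $D$-gaps at $x$ tends to zero as $D \to \infty$. A set is \emph{$s$-diffuse}, if it contains a Borel set of positive measure for some diffuse measure whose lower local dimension is at least $s$ almost everywhere. A subset of a circle is $s$-diffuse, if the corresponding set of angles is. \end{definition}

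Ahlfors $s$-regular measures with $s > 0$, and more generally uniformly perfect measures, have no $D$-gaps at small scales once $D$ is large. So they are diffuse. The main result is the following.

\begin{thm}\label{main} Let $\calF$ be a $(k,A)$-cinematic family, let $0 < s \leq 1$, and let $E \subset \R^{2}$. Assume that $\{x \in [0,1] : (x,f(x)) \in E\}$ is $s$-diffuse for every $f \in \calF$. Then
\[ \Hd E \geq s + \min\{\Hd \calF,1\}. \]
\end{thm}

\begin{cor}\label{circles} Let $\calC$ be a non-empty family of circles, and assume that $E \subset \R^{2}$ meets every circle in $\calC$ in an $s$-diffuse set. Then $\Hd E \geq s + \min\{\Hd \calC,1\}$. \end{cor}

No measurability is assumed, and the pieces on different curves need not be related in any way. The bound is sharp for all $s$ and $t = \Hd \calC$. For $t \leq 1$, take concentric circles and the same $s$-regular set of angles on each. For $t > 1$, take $E = K \times \R$ with $K$ an $s$-regular set; this works for an open set of circles. For lines and uniformly perfect pieces, Theorem \ref{main} is contained in \cite{CSWZ}, but that result is not used here. The proof is elementary, and the case $s = 1$ gives a proof of Wolff's dimension theorem \cite{Wo1} which counts no tangencies.

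\subsection{Outline of the proof} Choose a random curve $f$ and a random point $x$ on its piece. A \emph{box} records $x$ to precision $2^{-c}$, and the curve $f$ near $x$ to precision $2^{-a}$. Thus, a box is a curved rectangle of dimensions $2^{-c} \times 2^{-a}$. If $c = 0$, the box identifies the curve, and if $c = a$, it identifies a point of $E$. The task is to move between these extremes without losing too much information.

The first step is a local statement (Section \ref{productSection}). Suppose that, inside a box, some derivative $f^{(j)}$ is not yet determined, and that it is nearly independent of the lower derivatives at most points $x$. Comparing two such points with Taylor's formula shows that the law of $f(x)$ is nearly invariant under a small translation. Diffuseness provides pairs of points at most scales. Hence $f(x)$ has nearly full entropy.

The second step (Section \ref{generalSection}) shows that the independence holds in most boxes, by two telescoping sums. It follows that, from any pair $(a,c)$, one can decrease $c$ in such a way that the information drops at least at the rate predicted by \eqref{goal}. The direction of the move depends on the highest undetermined derivative.

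Several of the ingredients have precedents. Rescaling a thick tube to expose a product structure is a technique of Orponen \cite{Or}. Deducing invariance from product structure and non-commutativity is the mechanism of the high entropy method of Einsiedler and Katok \cite{EK}. That near-invariance under translations forces uniformity at the corresponding scales is a simple relative of Hochman's inverse theorem \cite{Ho}. Finally, working with the information of one typical point imitates arguments with Kolmogorov complexity, as in \cite{LS}.

\section{Preliminaries and discretisation}

Logarithms are in base $2$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $k$ and $A$, unless otherwise stated. Entropy and mutual information are denoted by $H$ and $I$. For discrete random variables $U,V$, the \emph{information} $\iota(U \mid V)$ is the random variable
\[ \iota(U \mid V)(\omega) := -\log \Prob(U = U(\omega) \mid V = V(\omega)), \]
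and $\iota(U)$ is defined without the conditioning. The chain rule $\iota(U,V \mid W) = \iota(V \mid W) + \iota(U \mid V,W)$ holds pointwise. An \emph{atom} of $V$ is an event of the form $\{V = v\}$.

\begin{lemma}\label{info} Let $\lambda > 0$. Each of the following fails with probability at most $2^{-\lambda}$.
\begin{itemize}
\item[(a)] $\iota(U \mid V) \leq \log M + \lambda$, if $U$ takes at most $M$ values on every atom of $V$.
\item[(b)] $\iota(U \mid V,W) \leq \iota(U \mid V) + \lambda$.
\end{itemize}
\end{lemma}

\begin{proof} One has $\E\, 2^{\iota(U \mid V)} \leq M$ and $\E\, 2^{\iota(U \mid V,W) - \iota(U \mid V)} \leq 1$. Apply Markov's inequality. \end{proof}

I also use two standard facts, see \cite{CT}. By Pinsker's inequality, the law of $(U,V)$ is within total variation distance $I(U;V)^{1/2}$ of the product of its marginals. By Fano's inequality, two laws on $M$ points at total variation distance $\alpha$ have entropies differing by at most $\alpha \log M + 1$.

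Given an irrational $\zeta \in (0,1)$, let $\calD_{c}$ be the partition of $\R$ into the intervals $\zeta + 2^{-c}[i,i + 1)$, $i \in \Z$. For $x \in [0,1]$, let $\calD_{c}(x)$ be the interval containing $x$, and let $x_{c}$ be the left endpoint of $\calD_{c}(x) \cap [0,1]$. Thus $x_{c}$ determines $\calD_{c}(x)$. Statements about functions ``on $\calD_{c}(x)$'' refer to $\calD_{c}(x) \cap [0,1]$.

Now let $n$ be a large integer, and let $(f,x) \in \calF \times [0,1]$ be a random pair, where $f$ takes finitely many values. Given $(f,x)$ and $c \geq 0$, draw $x'$ from the law of $x$ conditioned on $(f,x_{c})$. The level $c$ is \emph{good} for $(f,x)$, if
\begin{equation}\label{good} \Prob(|x' - x| \geq 2^{-c}/\log n \mid f,x) \geq \tfrac{1}{4}. \end{equation}
Here is the discretised version of Theorem \ref{main}.

\begin{proposition}\label{discrete} For all $k,A \geq 1$, $s,t \in [0,1]$ and $\eta > 0$, there exists $\epsilon > 0$ such that the following holds for all large $n$. Let $\calF$ be $(k,A)$-cinematic, and let $\zeta$ and $(f,x)$ be as above. Assume that
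\begin{itemize}
\item[(i)] $\Prob(\|f - g\| \leq r) \leq 2^{\epsilon n}r^{t}$ for all $g \in \calF$ and $r \geq 2^{-n}$,
\item[(ii)] $\Prob(x \in J \mid f) \leq 2^{(\epsilon - s)n}$ for all $J \in \calD_{n}$,
\item[(iii)] the expected number of levels $c \in \{0,\ldots,n\}$ which are not good is at most $\epsilon n$.
\end{itemize}
Then any family of squares of side $2^{-n}$ which almost surely covers $(x,f(x))$ has at least $2^{(s + t - \eta)n}$ members.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{discrete}] If $\Hd \calF = 0$, a single curve gives the bound. Otherwise, fix $0 < s_{0} < s$, $0 < t < \min\{\Hd \calF,1\}$ and $\eta > 0$, and let $\epsilon$ be given by Proposition \ref{discrete} for $s_{0},t,\eta$. I assume that $\Hd E < \sigma := s_{0} + t - 2\eta$, and derive a contradiction.

Fix an integer $p$ with $2^{-p} \leq \epsilon/10$. For every $f \in \calF$, there are a probability measure $\nu_{f}$, a Borel set $Z_{f} \subset \{x \in [0,1] : (x,f(x)) \in E\}$, and integers $D,N$ with the following properties. First, $\nu_{f}(Z_{f}) \geq 1/N$. Second, for all $x \in Z_{f}$ and $n \geq N$, one has $\nu_{f}(B(x,2^{-n})) \leq 2^{-s_{0}n}$, and at most $2^{-p}n$ integers $c \leq n$ are $D$-gaps at $x$. After passing to a subfamily, $D$ and $N$ are independent of $f$, and $\kappa := \calH^{t}_{\infty}(\calF) > 0$.

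Let $n_{1}$ be large. Cover $E$ by families $\calS_{n}$, $n \geq n_{1}$, of dyadic squares of side $2^{-n}$, with $|\calS_{n}| \leq 2^{\sigma n}$. Let $Z_{f,n}$ consist of those $x \in Z_{f}$ for which $(x,f(x))$ is covered by $\calS_{n}$. By pigeonholing twice, there is $n \geq n_{1}$ such that
\[ \calF_{n} := \{f \in \calF : \nu_{f}(Z_{f,n}) \geq 1/(Nn^{2})\} \]
satisfies $\calH^{t}_{\infty}(\calF_{n}) \geq \kappa/n^{2}$. By \eqref{cinematic}, the map $f \mapsto (f^{(i)}(0))_{i \leq k}$ embeds $\calF$ bi-Lipschitzly into $\R^{k + 1}$. So the discrete Frostman lemma \cite[Proposition A.1]{FO}, whose proof works in every dimension, applies. It gives a finite subset of $\calF_{n}$ of cardinality $\gtrsim \kappa n^{-2}2^{tn}$, with $\lesssim (2^{n}r)^{t}$ elements in every ball of radius $r \geq 2^{-n}$. Let $f$ be uniformly distributed on this subset. Given $f$, draw $x$ from the normalised restriction $\nu_{f}'$ of $\nu_{f}$ to $Z_{f,n}$. Then (i) and (ii) hold, with $s_{0}$ in place of $s$, if $n_{1}$ is large.

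It remains to arrange (iii). Write $D' := D + p$. Call $c$ a \emph{boundary level} for $x$, if $x$ is within $2^{-c - p}$ of an endpoint of $\calD_{c}(x)$. By averaging, one can choose $\zeta$ so that the expected number of boundary levels $c \leq n + D'$ is at most $2^{1 - p}(n + D' + 1)$. Suppose that $c$ and $c + D'$ are not boundary levels, and that $c + p$ is not a $D$-gap. Then
\begin{equation}\label{half} \nu_{f}(\calD_{c + D'}(x)) \leq \tfrac{1}{2}\nu_{f}(\calD_{c}(x)). \end{equation}
If in addition
\begin{equation}\label{threeq} \nu_{f}'(\calD_{c + D'}(x)) \leq \tfrac{3}{4}\nu_{f}'(\calD_{c}(x)), \end{equation}
then $c$ is good, provided that $\log n \geq 2^{D' + p}$.

Let $K_{c}$ be the relative entropy of $\nu_{f}'$ with respect to $\nu_{f}$ on the partition $\calD_{c}$. It is non-decreasing in $c$, and $0 \leq K_{c} \leq \log(Nn^{2})$. By the chain rule and Pinsker's inequality, the $\nu_{f}'$-probability that \eqref{half} holds and \eqref{threeq} fails is at most $8(K_{c + D'} - K_{c})$. Altogether, the expected number of levels which are not good is at most
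\[ 2^{-p}(n + p) + 2^{2 - p}(n + D' + 1) + 8D'\log(Nn^{2}) \leq \epsilon n. \]
Proposition \ref{discrete} now gives $|\calS_{n}| \geq 2^{(\sigma + \eta)n}$, a contradiction. \end{proof}

\begin{proof}[Proof of Corollary \ref{circles}] Diffuseness and local dimension are preserved under restriction to open intervals, and under bi-Lipschitz maps. By the countable stability of Hausdorff dimension, and a rotation by a multiple of $\pi/2$, one may therefore assume the following. The parameters $(z_{1},z_{2},r)$ lie in a small closed ball. There is a compact interval $J$ with $|x - z_{1}| \leq 0.95r$ for all $x \in J$ and all parameters in this ball. Each function
\[ f(x) = z_{2} + \sqrt{r^{2} - (x - z_{1})^{2}}, \qquad x \in J, \]
with $(z_{1},z_{2},r) \in \calC$ has its graph in $E$ over an $s$-diffuse set. The centre and radius are smooth functions of $(x,f(x),f'(x),f''(x))$ in the region $f'' < 0$, by the formula for the osculating circle. Hence, after rescaling $J$ to $[0,1]$, these functions form a $(2,A)$-cinematic family which is bi-Lipschitz equivalent to $\calC$. Theorem \ref{main} applies. \end{proof}

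\section{Product-like families}\label{productSection}

This section contains the local statement, Proposition \ref{product}. Informally, it says the following. If a random function $P$ has a non-trivial $j^{th}$ derivative, and this derivative is independent of the lower ones at a diffuse set of points $u$, then $P(u)$ has full entropy. Here, the implicit constants depend on $j$ and $C$.

Fix $j,C \geq 1$. Let $m$ be a large integer, and write
\[ R := m^{2}, \qquad L := (\log m)^{2}, \qquad \rho_{i} := 2^{m - (j - i)R}, \quad 0 \leq i < j. \]
Let $J \subset [0,1]$ be an interval, and let $(P,u)$ be a random pair with finitely many values in $C^{j}(J) \times J$. Let $Y = Y(P) \in \Z$, $\Phi = \Phi(P)$ and $\Lambda = \Lambda(P,u)$ be random variables such that $\Phi$ determines $Y$, and $\Lambda$ determines $u$. In the following hypotheses, $P_{1},P_{2}$ are arbitrary values of $P$.

\begin{itemize}
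\item[(P1)] $|P| \leq C2^{m}$. If $\Delta = |Y(P_{1}) - Y(P_{2})|$, then $|P_{1}^{(j)} - P_{2}^{(j)}| \leq C(\Delta + 1)2^{-m}$ on $J$. If $\Delta \geq C$, then also $|P_{1}^{(j)} - P_{2}^{(j)}| \geq \Delta 2^{-m}/C$ on $J$.
\item[(P2)] If $\Phi(P_{1}) = \Phi(P_{2})$, then $|P_{1}^{(i)} - P_{2}^{(i)}| \leq \rho_{i}$ on $J$ for all $i < j$. If $\Lambda(P_{1},v) = \Lambda(P_{2},v)$, the same inequalities hold at the point $v$.
\item[(P3)] $I(u;\Phi) + I(Y;\Lambda) \leq m^{-1/2}$.
\item[(P4)] $\Prob(\iota(Y) \geq \sqrt{m}) \geq 1/\log m$.
\item[(P5)] Call two values $v,v'$ of $u$ \emph{$l$-partners}, if $2^{-l}/L \leq |v - v'| \leq 2^{-l}$. There are numbers $\gamma_{l} \geq 0$, $0 \leq l < R - 3m$, such that for every $V \subset J$,
\[ \Prob(\text{$u$ has no $l$-partner outside $V$}) \leq \gamma_{l} + 4\Prob(u \in V). \]
\end{itemize}

\begin{proposition}\label{product} Assume \textup{(P1)--(P5)}, and let $X = \lfloor (P(u) + \alpha(u))/\rho_{0} \rfloor$, where $\alpha \colon J \to \R$ is any function. Then
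\[ \E\,(jR - \iota(X \mid u))_{+} \leq j\sum_{l} \gamma_{l} + o(R) \]
as $m \to \infty$, where the error term depends only on $j$ and $C$. \end{proposition}

\begin{proof} Let $\tilde{u},\tilde{Y}$ be copies of $u,Y$, independent of each other and of $(P,u)$. For $v \in J$, write $T_{v}P := (P^{(i)}(v))_{0 \leq i < j}$.

\emph{Step 1: independence at fixed points.} Let $\Psi$ be the class of functions $\psi \colon \R^{j} \to [-1,1]$ such that $|\psi(z) - \psi(z')| \leq 1/m$ whenever $|z_{i} - z_{i}'| \leq \rho_{i}$ for all $i$. Define
\[ d(v,y) := \sup_{\psi \in \Psi} |\E[\psi(T_{v}P) \mid Y = y] - \E\,\psi(T_{v}P)|. \]
I claim that
\begin{equation}\label{dsmall} \E\, d(\tilde{u},\tilde{Y}) \lesssim m^{-1/4}. \end{equation}
Choose $\psi_{v,y} \in \Psi$ for which the difference above, without absolute values, is at least $d(v,y)/2$. Then it suffices to check that
\[ \E\,\psi_{\tilde{u},Y}(T_{\tilde{u}}P) \approx \E\,\psi_{u,Y}(T_{u}P) \approx \E\,\psi_{u,\tilde{Y}}(T_{u}P) \approx \E\,\psi_{\tilde{u},\tilde{Y}}(T_{\tilde{u}}P), \]
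with errors $O(m^{-1/4})$. For the first and third comparisons, replace $P$ by a representative $P_{\Phi}$ depending only on $\Phi$. By (P2), this costs $O(1/m)$. By (P3), the laws of $(u,\Phi)$ and $(\tilde{u},\Phi)$ are $m^{-1/4}$-close, which gives the comparisons. For the second one, replace $T_{u}P$ by a representative depending only on $\Lambda$, and use the closeness of the laws of $(Y,\Lambda)$ and $(\tilde{Y},\Lambda)$.

\emph{Step 2: two values of $Y$.} By \eqref{dsmall} and (P4), the values $y$ with
\[ \Prob(Y = y) \leq 2^{-\sqrt{m}} \quad \text{and} \quad \E\,d(\tilde{u},y) \leq m^{-1/5} \]
have total probability at least $1/(2\log m)$. So two of them, say $y_{1},y_{2}$, satisfy $\Delta := |y_{1} - y_{2}| \geq 2^{\sqrt{m}/2}$. Fix values $P_{1},P_{2}$ of $P$ with $Y(P_{e}) = y_{e}$, and let
\[ V := \{v : d(v,y_{1}) + d(v,y_{2}) > m^{-1/10}\}. \]
Then $\Prob(u \in V) \leq 2m^{-1/10}$.

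\emph{Step 3: translation invariance.} Let $0 \leq l < R - 3m$, and let $v,v' \notin V$ be $l$-partners. Let
\begin{equation}\label{scales} r = L\Delta 2^{-m} \cdot 2^{-jl - i}, \qquad 0 \leq i < j, \end{equation}
and let $\varphi \colon \R \to [-1,1]$ be $(2/r)$-Lipschitz. I claim that
\begin{equation}\label{invariance} |\E\,\varphi(P(v) + r) - \E\,\varphi(P(v))| \lesssim 1/L. \end{equation}
By Taylor's formula, $P(v) = W + Z(P)$, where
\[ W = \sum_{i < j} P^{(i)}(v')\frac{(v - v')^{i}}{i!}, \qquad Z(P) = \int_{v'}^{v} P^{(j)}(w)\frac{(v - w)^{j - 1}}{(j - 1)!} \, dw. \]
Write $z_{e} := Z(P_{e})$ and $\tau := z_{1} - z_{2}$. By (P1), one has $|Z(P) - z_{e}| \lesssim 2^{-m - jl}$ on the event $\{Y = y_{e}\}$. Moreover, the continuous function $P_{1}^{(j)} - P_{2}^{(j)}$ has constant sign, so
\begin{equation}\label{tau} L^{-j}\Delta 2^{-m - jl} \lesssim |\tau| \lesssim \Delta 2^{-m - jl}. \end{equation}
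For any $a \in \R$, the variables $\varphi(P(v) + a)$ and $\varphi(W + a)$ have the form $\psi(T_{v}P)$ and $\psi'(T_{v'}P)$ with $\psi,\psi' \in \Psi$. This is because
\[ r^{-1}\sum_{i < j} \rho_{i}2^{-il} \lesssim 2^{m + jl} \cdot 2^{m - jl - (R - l)} \leq 2^{-m}. \]
Consequently, for $e \in \{1,2\}$,
\begin{align*} \E\,\varphi(P(v) + a) & = \E[\varphi(P(v) + a) \mid Y = y_{e}] + O(m^{-1/10})\\
& = \E[\varphi(W + z_{e} + a) \mid Y = y_{e}] + O(m^{-1/10} + 1/\Delta)\\
& = \E\,\varphi(W + z_{e} + a) + O(m^{-1/10}). \end{align*}
Use this with $e = 1$, and then with $e = 2$ and $a + \tau$ in place of $a$. The right hand sides agree, so
\[ |\E\,\varphi(P(v) + a + \tau) - \E\,\varphi(P(v) + a)| \lesssim m^{-1/10}, \qquad a \in \R. \]
By \eqref{tau}, the number $r$ is within $|\tau| \lesssim r/L$ of a multiple $p\tau$ with $|p| \lesssim L^{j + 1}$. Iterating $|p|$ times gives \eqref{invariance}, since $L^{j + 1}m^{-1/10} \lesssim 1/L$.

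\emph{Step 4: entropy.} I use the averaged entropy at scale $r$, as in \cite{Va}. Let $U$ be uniform on $[0,1]$ and independent of everything else, and let $h$ denote differential entropy. Set
\[ H_{r}(v) := h(P(v) + rU) - \log r = \int_{0}^{1} H(\lfloor P(v)/r + a \rfloor) \, da \geq 0. \]
If $B \in \{0,1\}$ is an independent fair bit, then $rU + rB$ is uniform on $[0,2r]$. Hence
\[ H_{r}(v) - H_{2r}(v) = 1 - I(B;P(v) + rU + rB) \geq 0. \]
The mutual information here is at most the total variation distance between the laws of $P(v) + rU$ and $P(v) + rU + r$. Indeed, off an event of this probability, the two laws can be sampled without looking at $B$. For $|g| \leq 1$, the function $\varphi(a) = \E\,g(a + rU)$ is $(2/r)$-Lipschitz. Therefore \eqref{invariance} gives
\[ H_{r}(v) - H_{2r}(v) \geq 1 - O(1/L) \]
for the $j$ scales \eqref{scales}, whenever $v \notin V$ has an $l$-partner outside $V$. By (P5), this applies to $v = \tilde{u}$ with probability at least $1 - \gamma_{l} - 10m^{-1/10}$. As $l$ and $i$ vary, the scales \eqref{scales} form a geometric progression with ratio $2$, and all of them exceed $\rho_{0}$. Summing over them yields
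\[ \E\,H_{\rho_{0}}(\tilde{u}) \geq jR - j\sum_{l} \gamma_{l} - o(R). \]

Finally, I pass from $\tilde{u}$ to $u$. Up to errors $O(1)$, the quantities $\E\,H_{\rho_{0}}(\tilde{u})$ and $H(X \mid u)$ equal
\[ H(\lfloor P_{\Phi}(\tilde{u})/\rho_{0} \rfloor \mid \tilde{u}) \quad \text{and} \quad H(\lfloor P_{\Phi}(u)/\rho_{0} \rfloor \mid u). \]
These variables take $O(2^{jR})$ values by (P1). So the two entropies differ by $o(R)$, by (P3) and Fano's inequality. Also, $X$ takes $O(2^{jR})$ values for given $u$, so $\E(\iota(X \mid u) - jR)_{+} \lesssim 1$ by Lemma \ref{info}(a). Hence
\[ \E(jR - \iota(X \mid u))_{+} \leq jR - H(X \mid u) + O(1), \]
and the proposition follows. \end{proof}

\section{General families}\label{generalSection}

I now prove Proposition \ref{discrete}, by contradiction. If it fails, there is a sequence $n \to \infty$ of counterexamples with $\epsilon = o(1)$, in which $(x,f(x))$ is covered by fewer than $2^{(s + t - \eta)n}$ squares of side $2^{-n}$. All the $o(\cdot)$ notation refers to this sequence. Write
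\[ m := \lfloor n^{1/5} \rfloor, \qquad R := m^{2}, \qquad \lambda := (\log n)^{2}. \]
The notation $U \prec V$ means that $U$ takes $O(1)$ values on every atom of $V$.

\subsection{Boxes} For $a \in \Z$ and $y \in \R$, let $[y]_{a} := \lfloor 2^{a}(y + \xi) \rfloor$. The number $\xi \in [0,1)$ will be chosen in Lemma \ref{nested}. Note that $[y]_{a + 1}$ determines $[y]_{a}$. For an integer vector $v = (c;a_{0},\ldots,a_{k})$ with $c \geq 0$, the \emph{box} of type $v$ is the random variable
\[ Q(v) := \big(x_{c},[f(x_{c})]_{a_{0}},\ldots,[f^{(k)}(x_{c})]_{a_{k}}\big). \]
The vector $v$ is \emph{admissible}, if $0 \leq a_{i} - a_{i + 1} \leq c$ for all $i < k$. Vectors are ordered coordinatewise, $v \vee v'$ is the coordinatewise maximum, and $|v|$ is the $\ell^{1}$-norm.

\begin{lemma}\label{coherence} Let $v = (c;a_{0},\ldots,a_{k})$ be admissible, and let $h$ be the difference of two functions in $\calF$. If $|h^{(i)}| \leq 2^{-a_{i}}$ for all $i$ at one point of an interval $J \subset [0,1]$ of length at most $2^{-c}$, then $|h^{(i)}| \lesssim 2^{-a_{i}}$ on $J$ for all $i$.

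Consequently, if $v' \geq v$, then $Q(v) \prec Q(v')$, and $Q(v')$ takes $O(2^{|v' - v|})$ values on every atom of $Q(v)$. \end{lemma}

\begin{proof} Since $a_{k}$ is the smallest of the $a_{i}$, \eqref{cinematic} gives $|h^{(k)}| \leq A2^{-a_{k}}$. Now integrate repeatedly, using $2^{-c - a_{i + 1}} \leq 2^{-a_{i}}$. For the consequences, apply the first claim on $\calD_{c}(x)$, which contains the base points of both boxes. \end{proof}

\subsection{Chains of boxes} A \emph{chain} is a triple of integers $(j,b,c_{0})$ with $1 \leq j \leq k$, $0 \leq b \leq n$ and $2m \leq c_{0} \leq n$. Along a chain, $f^{(j)}$ will be known to the fixed precision $2^{-b}$, while $x$ and the lower derivatives are gradually revealed. Define the admissible vector
\[ v_{0} := \big(c_{0};(b + (j - i)c_{0} + m\sgn(i - j))_{0 \leq i \leq k}\big), \]
and the random variable
\[ Y := [f^{(j)}(x_{c_{0}})]_{b + m}. \]
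For $q \geq 0$, write $c_{q} := c_{0} + qR$, and set
\[ \Lambda_{q} := \big(x_{c_{q}},([f^{(i)}(x_{c_{q}})]_{b + (j - i)c_{q} - m})_{0 \leq i < j}\big), \qquad B_{q} := (Q(v_{0}),\Lambda_{q}). \]
Thus $B_{q}$ is a function of $(f,x_{c_{q}})$, and $B_{0}$ is equivalent to $Q(v_{0})$. A \emph{step} is a chain together with an index $q$ such that $c_{q + 1} \leq n$. There are $O(n^{3}/R)$ steps.

\begin{lemma}\label{top} Consider two outcomes in the same atom of $Q(v_{0})$. Let $h$ be the difference of their functions, and let $\Delta$ be the absolute difference of their values of $Y$. Then, on $\calD_{c_{0}}(x)$, one has $|h^{(j)}| \lesssim (\Delta + 1)2^{-b - m}$. If $\Delta$ exceeds a constant, then also $|h^{(j)}| \gtrsim \Delta 2^{-b - m}$ on $\calD_{c_{0}}(x)$. \end{lemma}

\begin{proof} By definition, $|h^{(j)}(x_{c_{0}})| = (\Delta + O(1))2^{-b - m}$. If $j < k$, Lemma \ref{coherence} gives $|h^{(j + 1)}| \lesssim 2^{c_{0} - b - m}$ on $\calD_{c_{0}}(x)$. So $h^{(j)}$ varies by $O(2^{-b - m})$ there, and both claims follow.

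If $j = k$, Lemma \ref{coherence} gives $|h^{(i)}| \lesssim 2^{m - b - c_{0}} \leq 2^{-b - m}$ on $\calD_{c_{0}}(x)$ for all $i < k$. By \eqref{cinematic},
\[ |h^{(k)}(y)| \lesssim |h^{(k)}(y')| + 2^{-b - m}, \qquad y,y' \in \calD_{c_{0}}(x) \cap [0,1]. \]
Taking $y' = x_{c_{0}}$ gives the upper bound, and taking $y = x_{c_{0}}$ gives the lower bound. \end{proof}

The partitions $B_{q}$ are not exactly nested. The term $-m$ in the definition of $\Lambda_{q}$ is there to make them very nearly so.

\begin{lemma}\label{nested} For every step, $B_{q} \prec B_{q + 1}$. One can choose $\xi$ so that $H(B_{q} \mid B_{q + 1}) \leq 2^{-m/2}$ for all steps. \end{lemma}

\begin{proof} Let $h$ be the difference of the functions of two outcomes in one atom of $B_{q + 1}$. By Lemma \ref{coherence}, $|h^{(j)}| \lesssim 2^{-b}$ on $\calD_{c_{0}}(x)$. For $i < j$, one has $|h^{(i)}(x_{c_{q + 1}})| \leq 2^{-b - (j - i)c_{q}}$, since $R \geq m$. Integrating over $\calD_{c_{q}}(x)$ gives
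\[ |h^{(i)}(x_{c_{q}})| \lesssim 2^{-b - (j - i)c_{q}}, \qquad i < j. \]
This is $O(2^{-m})$ times the length of the corresponding cell in $\Lambda_{q}$. In particular, $B_{q} \prec B_{q + 1}$.

Let $\mathcal{E}$ be the event that some $f^{(i)}(x_{c_{q}})$, $i < j$, lies within this distance of an endpoint of its cell. If an atom of $B_{q + 1}$ is not contained in $\mathcal{E}$, then $B_{q}$ is constant on it. So $H(B_{q} \mid B_{q + 1}) \lesssim \Prob(\mathcal{E})$. The cells have length at most $1$, so the average of $\Prob(\mathcal{E})$ over $\xi \in [0,1)$ is $O(2^{-m})$. Summing over the $O(n^{3})$ steps proves the lemma. \end{proof}

\subsection{Most steps are product-like} For a given step, write
\[ u := x_{c_{q + 1}}, \qquad X := [f(u)]_{b + jc_{q + 1} - m}. \]
Both variables are determined by $B_{q + 1}$. The \emph{deficiency} of the step is the random variable
\[ \Def := \mathbf{1}_{\{\iota(Y \mid B_{q}) \geq \sqrt{m}\}} \cdot \frac{(jR - \iota(X \mid B_{q},u))_{+}}{R} \in [0,k]. \]

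\begin{lemma}\label{deficiency} The sum of $\E\,\Def$ over all steps is $o(n^{3}/R)$. \end{lemma}

\begin{proof} Let $\Phi$ be the variable $B_{q}$ defined with $b + 2kR$ in place of $b$. Then $\Phi$ determines $B_{q}$ and $Y$.

I start with the two telescoping sums. For a fixed chain, $Y$ takes at most $2^{m}$ values on each atom of $B_{0}$. So, by Lemma \ref{nested},
\begin{align*} \sum_{q} I(Y;B_{q + 1} \mid B_{q}) & \leq \sum_{q} [H(Y \mid B_{q}) - H(Y \mid B_{q + 1}) + H(B_{q} \mid B_{q + 1})]\\ & \leq m + 1. \end{align*}
For fixed $j,c_{0},q$, the variables $B_{q}$ are exactly nested in $b$, and $H(u \mid B_{q}) \leq R$. Hence
\[ \sum_{b} I(u;\Phi \mid B_{q}) = \sum_{b} [H(u \mid B_{q}) - H(u \mid \Phi)] \leq 2kR^{2}. \]
Since $R^{2} \leq n/m$, these estimates give
\begin{equation}\label{MI} \sum_{\text{steps}} [I(Y;B_{q + 1} \mid B_{q}) + I(u;\Phi \mid B_{q})] \lesssim n^{2}R \leq \frac{1}{m} \cdot \frac{n^{3}}{R}. \end{equation}

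Now fix a step, and condition on an atom of $B_{q}$. Then $x_{c_{q}}$ is fixed, and $Y,\Phi$ are functions of $f$. Let $f_{0}$ be a value of $f$ in the atom. Rescale $\calD_{c_{q}}(x) \cap [0,1]$ to an interval $J \subset [0,1]$, rescale $u$ accordingly, and define
\[ P(v) := 2^{b + jc_{q}}(f - f_{0})(x_{c_{q}} + 2^{-c_{q}}v), \qquad v \in J. \]
By \eqref{cinematic}, $P$ determines $f$. I check the hypotheses of Proposition \ref{product}, with $\Lambda = \Lambda_{q + 1}$. The variable $X$ has the form required there.

By Lemma \ref{coherence}, $|P^{(j)}| \lesssim 1$. By the definition of $\Lambda_{q}$, $|P^{(i)}(0)| \leq 2^{m}$ for $i < j$. Hence $|P| \lesssim 2^{m}$. The rest of (P1) is Lemma \ref{top}. The same integration shows that, if $\Phi(P_{1}) = \Phi(P_{2})$, then $|P_{1}^{(i)} - P_{2}^{(i)}| \lesssim 2^{m - 2kR}$ on $J$ for $i < j$. This gives the first half of (P2), and the second half is the definition of $\Lambda_{q + 1}$.

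For (P5), let $\gamma_{l}$ be the probability, conditioned on the atom, that the level $c_{q} + l$ is not good. Draw $x'$ as in \eqref{good} at this level, and let $u'$ be the rescaling of $x'_{c_{q + 1}}$. The atom is determined by $(f,x_{c_{q}})$, so $u'$ has the same conditional law as $u$. If the level is good for $(f,x)$, then with probability at least $1/4$,
\[ 2^{-l} \geq |u - u'| \geq 2^{-l}/\log n - 2^{-R} \geq 2^{-l}/(\log m)^{2}. \]
If, moreover, $u$ has no $l$-partner outside $V$, it follows that $\Prob(u' \in V \mid f,x) \geq 1/4$. By Markov's inequality, this proves (P5).

It remains to sum. By \eqref{MI} and Markov's inequality, the atoms violating (P3) contribute $O(m^{-1/2}n^{3}/R)$ to the sum of the expected deficiencies. On an atom violating (P4), the conditional expectation of $\Def$ is at most $k/\log m$. On the remaining atoms, Proposition \ref{product} bounds it by $kR^{-1}\sum_{l} \gamma_{l} + o(1)$. For a fixed chain, every level has at most one representation as $c_{q} + l$. So, by (iii), the terms $\gamma_{l}$ contribute $o(n/R)$ for each of the $O(n^{2})$ chains. \end{proof}

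\subsection{Choosing a typical point} Let $\Sigma$ be the first square in the covering family which contains $(x,f(x))$. Consider the variables $\Sigma$, $f$, $x_{c}$, $Q(v)$, $Y$, $B_{q}$ and $X$, for all integer parameters of size $O(n)$. There are $n^{O(1)}$ of them. By Lemmas \ref{info} and \ref{deficiency}, one can fix an outcome $\omega = \omega_{n}$ with the following two properties:
\begin{itemize}
\item Lemma \ref{info}(a) and (b) hold at $\omega$, with $\lambda = (\log n)^{2}$, whenever $U,V,W$ are tuples of at most five of these variables.
\item The sum of $\Def(\omega)$ over all steps is $o(n^{3}/R)$.
\end{itemize}
From now on, all informations are evaluated at $\omega$. In particular, $U \prec V$ implies $\iota(U) \leq \iota(V) + O(\lambda)$.

Let $v,v'$ be admissible. Comparing both with $v \vee v'$ by Lemma \ref{coherence} gives
\begin{equation}\label{lipschitz} |\iota(Q(v)) - \iota(Q(v'))| \lesssim |v - v'| + \lambda. \end{equation}
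Suppose further that $v \leq v'$, with first coordinates $c \leq c'$. Then $(Q(v),x_{c'}) \prec Q(v')$, and $Q(v)$ is a function of $(f,x_{c})$. So, by Lemma \ref{info}(b),
\begin{equation}\label{basic0} \iota(Q(v')) \geq \iota(Q(v)) + \iota(x_{c'} \mid f,x_{c}) - O(\lambda). \end{equation}
Moreover, $\iota(x_{c'} \mid f,x_{c}) = \iota(x_{c'} \mid f) - \iota(x_{c} \mid f)$ lies in $[0,c' - c + \lambda]$.

Let $\calK$ be the compact set of real admissible vectors with $c,a_{0} \in [0,1]$. For $v \in \calK$, the vector $nv$ is within $O(1)$ of an admissible integer vector $v^{(n)}$: round down $c$, $a_{0}$ and the differences $a_{i} - a_{i + 1}$. By \eqref{lipschitz} and the Arzel\`a--Ascoli argument, the limits
\[ G(v) := \lim \frac{\iota(Q(v^{(n)}))}{n}, \qquad S(c) := \lim \frac{\iota(x_{\lfloor cn \rfloor} \mid f)}{n} \]
exist uniformly along a subsequence, for $v \in \calK$ and $c \in [0,1]$. Both functions are Lipschitz with constant $O(1)$. By \eqref{basic0},
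\begin{equation}\label{basic} G(v') - G(v) \geq S(c') - S(c) \geq 0, \qquad v \leq v'. \end{equation}

The boxes described in the outline correspond to the vectors
\[ z(a,c) := (c;a,a - c,\ldots,a - kc), \qquad a,c \in [0,1]. \]
I claim that
\begin{equation}\label{boundary} S(0) = 0, \quad S(1) \geq s, \quad G(z(a,0)) \geq ta, \quad G(z(1,1)) \leq s + t - \eta. \end{equation}
The first claim is clear, and the second follows from (ii). The third follows from (i), since by \eqref{cinematic} an atom of $Q(0;a,\ldots,a)$ confines $f$ to a ball of radius $A2^{-a}$. For the last one, note that $Q(n;n,0,-n,\ldots) \prec \Sigma$, because the derivatives of $f$ are bounded. Also, $\iota(\Sigma) \leq (s + t - \eta)n + \lambda$ by the counter assumption.

\subsection{Gaining information along a chain} Let $e_{j}$ be the unit vector in the coordinate $a_{j}$. The next lemma is the macroscopic form of Lemma \ref{deficiency}.

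\begin{lemma}\label{key} Let $1 \leq j \leq k$, $0 < c' < c \leq 1$ and $0 \leq b \leq 1 - jc$. Write
\[ z' := z(b + jc',c') \quad \text{and} \quad w := z' \vee z(b + jc,c). \]
If $0 < \theta < (c - c')/10$ and $G(w + \theta e_{j}) > G(w)$, then
\[ G(w) - G(z') \geq S(c) - S(c') + j(c - c') - O(\theta). \]
\end{lemma}

\begin{proof} Let $\bar{b},\bar{c},\bar{c}'$ be the integer parts of $bn,cn,c'n$. For integers $\beta \in [\bar{b},\bar{b} + \theta n]$, let $w_{\beta}$ be the vector with first coordinate $\bar{c}$, and
\[ a_{i} = \bar{b} + (j - i)\bar{c} \quad (i < j), \qquad a_{j} = \beta, \qquad a_{i} = \bar{b} - (i - j)\bar{c}' \quad (i > j). \]
These vectors are admissible, and they run from $nw + O(1)$ to $n(w + \theta e_{j}) + O(1)$. The boxes $Q(w_{\beta})$ are nested. By hypothesis, $\iota(Q(w_{\beta}))$ increases by at least $\kappa n$ over this range, for some fixed $\kappa > 0$ and all large $n$. Each increment $\iota(Q(w_{\beta + m}) \mid Q(w_{\beta}))$ is at most $m + \lambda$, and the sum of these increments over $\beta$ is at least $(\kappa - o(1))mn$. Hence, at least $\kappa n/2$ values of $\beta$ satisfy
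\begin{equation}\label{active} \iota(Q(w_{\beta + m}) \mid Q(w_{\beta})) \geq 2\sqrt{m}. \end{equation}
Consider the chains $(j,\beta,c_{0})$ with $\beta$ as in \eqref{active} and $\bar{c}' + 2\theta n \leq c_{0} \leq \bar{c}' + 3\theta n$. Their number is at least a fixed multiple of $n^{2}$. By the choice of $\omega$, one of them satisfies
\begin{equation}\label{goodchain} \sum_{q} \Def(\omega) = o(n/R). \end{equation}
Fix this chain, and let $N$ be the largest integer with $c_{N} \leq \bar{c} - \theta n$.

I next check that the indicator in the definition of $\Def$ equals $1$ for all $q < N$. For $q \leq N$, the admissible vectors $v_{0}$ and $(c_{q};(\beta + (j - i)c_{q})_{i})$ are both at most $w_{\beta}$, because $\bar{c}' + 2\theta n \leq c_{q} \leq \bar{c} - \theta n$. The box of the second vector determines $\Lambda_{q}$. So Lemma \ref{coherence} gives
\begin{equation}\label{BQ} B_{q} \prec Q(w_{\beta}), \qquad q \leq N. \end{equation}
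Moreover, Lemma \ref{top} with $\Delta = 0$ shows that $Q(w_{\beta + m}) \prec (Q(w_{\beta}),B_{q},Y)$. By the chain rule and Lemma \ref{info},
\[ \iota(Q(w_{\beta + m}) \mid Q(w_{\beta})) \leq \iota(Y \mid Q(w_{\beta}),B_{q}) + O(\lambda) \leq \iota(Y \mid B_{q}) + O(\lambda). \]
Thus \eqref{active} implies $\iota(Y \mid B_{q}) \geq \sqrt{m}$, as claimed.

Now let $q < N$. Using $B_{q} \prec B_{q + 1}$, then the fact that $B_{q + 1}$ determines $(u,X)$, and finally Lemma \ref{info}(b), one finds
\begin{align*} \iota(B_{q + 1}) - \iota(B_{q}) & \geq \iota(B_{q + 1} \mid B_{q}) - O(\lambda)\\
& \geq \iota(u \mid B_{q}) + \iota(X \mid B_{q},u) - O(\lambda)\\
& \geq \iota(x_{c_{q + 1}} \mid f,x_{c_{q}}) + jR - R\Def - O(\lambda). \end{align*}
Sum over $q < N$, and use \eqref{goodchain}, \eqref{BQ} and $N\lambda = o(n)$. This gives
\[ \iota(Q(w_{\beta})) - \iota(Q(v_{0})) \geq \iota(x_{c_{N}} \mid f) - \iota(x_{c_{0}} \mid f) + j(c_{N} - c_{0}) - o(n). \]
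Here $w_{\beta},v_{0},c_{N},c_{0}$ are within $O(\theta n)$ of $nw,nz',nc,nc'$, respectively. Divide by $n$ and let $n \to \infty$. \end{proof}

\subsection{Concluding the proof} Define the continuous function
\[ F(a,c) := G(z(a,c)) - S(c) - a, \qquad (a,c) \in [0,1]^{2}. \]

\begin{lemma}\label{descent} If $(a,c) \in [0,1]^{2}$ and $c > 0$, there is $(a',c') \in [0,1]^{2}$ with $c' < c$ and $F(a',c') \leq F(a,c)$. \end{lemma}

\begin{proof} Write $z := z(a,c)$ and $E_{i} := e_{i} + \ldots + e_{k}$, with $E_{k + 1} := 0$. Note that $z + \theta E_{i} \in \calK$ for $i \geq 1$ and $0 \leq \theta \leq c$. Call an index $i \in \{1,\ldots,k\}$ \emph{active}, if
\[ G(z + \theta E_{i}) > G(z), \qquad 0 < \theta \leq c. \]
Let $j$ be the largest active index, and let $j := 0$ if there is none. Then there is $\theta_{0} \in (0,c]$ with $G(z + \theta_{0}E_{j + 1}) = G(z)$.

One has $b := a - jc \geq 0$. This is clear if $j = 0$. If $j \geq 1$ and $b < 0$, then for small $\theta$ the coordinates $a_{j},\ldots,a_{k}$ of $z + \theta E_{j}$ are negative. The corresponding derivatives then meet $O(1)$ cells, so $j$ is not active.

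Let $\delta := \theta_{0}/(2k)$, and set
\[ (a',c') := (a - j\delta,c - \delta) \in [0,1]^{2}, \qquad z' := z(a',c'), \qquad w := z \vee z'. \]
The vector $w$ is obtained from $z$ by adding $(i - j)\delta$ to the coordinate $a_{i}$ for each $i > j$. Hence $z \leq w \leq z + \theta_{0}E_{j + 1}$, and so
\begin{equation}\label{free} G(w) = G(z). \end{equation}
I claim that
\begin{equation}\label{gain} G(w) - G(z') \geq S(c) - S(c') + j\delta. \end{equation}
For $j = 0$, this is \eqref{basic}. For $j \geq 1$ and $0 < \theta < \delta/10$, one has $w + \theta e_{j} \geq z + \theta E_{j}$. Since $j$ is active,
\[ G(w + \theta e_{j}) \geq G(z + \theta E_{j}) > G(z) = G(w). \]
So Lemma \ref{key} applies for all small $\theta$, and \eqref{gain} follows by letting $\theta \to 0$. Together, \eqref{free} and \eqref{gain} say that $F(a',c') \leq F(a,c)$. \end{proof}

The set $\{(a,c) \in [0,1]^{2} : F(a,c) \leq F(1,1)\}$ is compact and non-empty. Choose a point $(a,c)$ in it with minimal $c$. By Lemma \ref{descent}, $c = 0$. Using \eqref{boundary} and $t \leq 1$, one obtains
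\[ F(1,1) \geq F(a,0) \geq (t - 1)a \geq t - 1. \]
Consequently,
\[ G(z(1,1)) = F(1,1) + S(1) + 1 \geq s + t. \]
This contradicts the last inequality in \eqref{boundary}. Proposition \ref{discrete}, and with it Theorem \ref{main}, is proved.

\end{document}
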